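\documentclass{amsart}
\usepackage{amscd,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{lemmas}{Lemma}[subsection]
\newtheorem{propositions}[lemmas]{Proposition}
\newtheorem{theorems}[lemmas]{Theorem}
\newtheorem{corollarys}[lemmas]{Corollary}
\theoremstyle{definition}
\newtheorem{definitions}[lemmas]{Definition}
\newtheorem{step}{Step}
\def\Cscr{\mathcal C}\def\Escr{\mathcal E}\def\Hscr{\mathcal H}
\def\Nscr{\mathcal N}\def\Oscr{\mathcal O}\def\Sscr{\mathcal S}
\def\Tscr{\mathcal T}
\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\FF{\mathbb F}\def\SSp{\mathbb S}
\def\one{\mathbf 1}
\DeclareMathOperator{\Alg}{Alg}\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Der}{Der}
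\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\GT}{GT}
\DeclareMathOperator{\Def}{Def}\DeclareMathOperator{\Bb}{Bar}
\keywords{Deformation quantization, Hochschild complex, Grothendieck--Teichm\"uller group}
\title{On global formality in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that over any ring containing $1/2$ the Hochschild complex of a smooth
scheme is the unique $E_2$-algebra with anti-involution whose cohomology is the
algebra of poly-vector fields. In characteristic zero this gives the global
formality theorem. Over $\ZZ_p$-algebras it makes the Hochschild complex
equivariant for the even pro-$p$ Grothendieck--Teichm\"uller group. In
particular this group acts on the noncommutative deformations of every smooth
variety in odd characteristic.
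\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and motivation}
The aim of this paper is to find a form of the global formality theorem which
remains true when one may not divide by integers.

Let $X$ be a smooth scheme over a commutative ring $k$ and let $\Hscr_X$ be its
sheaf of Hochschild cochains. The cohomology sheaves of $\Hscr_X$ are the
sheaves of poly-vector fields $\wedge^j\Tscr_X$. If $k$ is a field of
characteristic zero then, by work of Kontsevich, Yekutieli and Van den Bergh
\cite{Ko01,Ye,VdB}, the sheaf of DG-Lie algebras $\Hscr_X[1]$ is formal. Thus
the noncommutative deformations of $X$ are described by a Maurer--Cartan
equation whose unknowns are, to first order, in
\begin{equation}\label{eq:three}
H^0(X,\wedge^2\Tscr_X),\qquad H^1(X,\Tscr_X),\qquad H^2(X,\Oscr_X).
\end{equation}
This equation is homogeneous if the three summands are given the degrees
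$1,0,-1$. So the deformation space has a symmetry ``$\hbar\mapsto\lambda\hbar$''.
Except for $\lambda=\pm1$ there is no trace of it in the definition of a
noncommutative deformation. For the quantum plane $yx=qxy$ it is
$q\mapsto q^\lambda$.

\medskip

It is pointed out in \cite[\S1]{VdB} that these methods do not reach
quantization in characteristic $p$, as studied in \cite{BK}. There are
good reasons for this. DG-Lie algebras no longer control deformation problems,
and one should use instead that $\Hscr_X$ is an algebra over the little discs
operad $E_2$. But this operad is itself not formal in characteristic $p$ (see
\cite{BH}), and even the Hochschild--Kostant--Rosenberg decomposition may fail
\cite{ABM}.

On the other hand $q\mapsto q^\lambda$ makes sense near $q=1$ in characteristic
$p$, for every $\lambda\in\ZZ_p^\times$. We will show that this is the general
picture. The symmetry behind the formality theorem exists integrally, for every
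smooth scheme and without any condition on the dimension or on liftability.

\medskip

Everything follows from a uniqueness statement. Let us say that a sheaf of
$E_2$-algebras with $H^0=\Oscr_X$ is of \emph{Schouten type} if its bracket and
its product identify its cohomology with $\wedge^\cdot\Tscr_X$. A \emph{real
structure} on it is a homotopy coherent anti-involution which is the identity on
$\Oscr_X$. See \S\ref{sec:real} and \S\ref{sec:def} for the precise
definitions. The Hochschild complex has a real structure since
$\Oscr_X=\Oscr_X^{\mathrm{op}}$.

\begin{theorem}\label{thm:A}
Let $k$ be a commutative ring containing $1/2$ and let $X$ be smooth,
quasi-compact and separated over $k$. Then the space of real sheaves of
$E_2$-algebras of Schouten type on $X$ is contractible. That is, each of them is
equivalent to $\Hscr_X$, and the equivalence is unique up to a contractible space
of choices.
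\end{theorem}

If $\QQ\subset k$ then an even Drinfeld associator turns the Schouten algebra
$\wedge^\cdot\Tscr_X$ into a real $E_2$-algebra. So Theorem \ref{thm:A} contains
the global formality theorem, in its multiplicative form \cite{DTT,CVdB}. See
\S\ref{sec:zero}.

Now let $p$ be an odd prime. The pro-$p$ Grothendieck--Teichm\"uller group
$\GT_p$ acts on the operad $C_\ast(E_2,\ZZ_p)$. It multiplies the bracket by the
cyclotomic character $\chi$. Let $G\subset\GT_p$ be the \emph{even} subgroup,
i.e.\ the centralizer of complex conjugation. We have $\chi(G)=\ZZ_p^\times$
(Lemma \ref{lem:G}).

\begin{theorem}\label{thm:B}
Let $k$ be any commutative $\ZZ_p$-algebra and let $X$ be as above. Then
$\Hscr_X$ is canonically a homotopy fixed point for the action of $G$ on sheaves
of $E_2$-algebras. The resulting operator $\psi_\sigma$, $\sigma\in G$, on the
underlying complex acts on $\wedge^j\Tscr_X$ by $\chi(\sigma)^{-j}$.
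\end{theorem}

\begin{theorem}\label{thm:C}
Assume in addition that $k$ is a field of characteristic $p$. Then $G$ acts on
the formal moduli problem $\Def_X$ of noncommutative deformations of $X$. On the
tangent space $\HH^2(X)$ and on the obstruction space $\HH^3(X)$ the element
$\sigma$ acts by $\chi(\sigma)\psi_\sigma$. In particular it acts by
$\chi(\sigma)^{-1}$, $1$, $\chi(\sigma)$ on the parts of $\HH^2(X)$ coming from
\eqref{eq:three}.
\end{theorem}

It follows for example that $\HH^\cdot(X)$ is a $\ZZ/(p-1)$-graded Gerstenhaber
algebra, that for $X$ proper the equations of the deformation space are
homogeneous modulo $p-1$, and that for $X$ affine the obstructions to
equivariant quantization occur only at the orders $\hbar^n$ with
$n\equiv2\bmod p-1$. For affine space the whole of $\GT_p$ acts, and hence so
does $\operatorname{Gal}(\overline\QQ/\QQ)$. See \S\ref{sec:sym} and
\S\ref{sec:defo}.

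We should also say what is not proved. We do not show that Poisson brackets in
characteristic $p$ can be quantized, and we do not treat $p=2$. For general $X$
we obtain an action of $G$ only, and not of $\GT_p$.

\medskip

Let us discuss earlier work. Proving formality by an operadic uniqueness argument
is Tamarkin's idea \cite{Ta1}. The closest predecessor of Theorem \ref{thm:A} is
the work of Pridham \cite{Pr}, who showed that in characteristic zero an
anti-involution kills the relevant obstructions. For $\QQ\subset k$ the theorem
is essentially due to him, and we have taken the use of the anti-involution from
there. His argument first replaces $E_2$ by the Gerstenhaber operad, which is
the step that is unavailable here.

That Galois groups should act in deformation quantization was proposed by
Kontsevich \cite{Ko99}. For smooth varieties in characteristic zero see
\cite{DRW}. Petersen \cite{Pe} deduced the formality of $E_2$ from the
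Grothendieck--Teichm\"uller action, and in \cite{CH,BH} the pro-$p$ action is
used to prove partial formality of the operad modulo $p$. Boavida de Brito and
Horel \cite{BH} express the hope for a corresponding version of Kontsevich's
theorem. Theorem \ref{thm:B} extends the weight structure on which their results
rest from the operad to the Hochschild complex.

\medskip

Here is the idea of the proof of Theorem \ref{thm:A}. Let $X$ be affine with
coordinate ring $A$. By Koszul duality an algebra of Schouten type becomes an
algebra over the $E_2$-Hochschild cohomology of $A$, and its underlying complex
becomes just $A$. Filtering this situation one finds that all obstructions are
dual to the homology of the $3$-sphere with coefficients in the symmetric algebra
on the vector fields. The anti-involution reflects this sphere in \emph{two}
coordinates, so it acts trivially. The comparison with the obstruction groups
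involves one more reflection. Hence the anti-involution acts on each of them by
$-1$. We never have to compute these groups, which are complicated in
characteristic $p$. Since the local uniqueness is up to a contractible space,
the globalization needs neither connections nor coordinate bundles.

In \S\ref{sec:rem} we list the facts on $E_2$-algebras which we use. The Koszul
duality is in \S\ref{sec:sch}, the affine case in \S\ref{sec:aff} and the proof
of Theorem \ref{thm:A} in \S\ref{sec:glob}. Theorems \ref{thm:B} and \ref{thm:C}
are proved in \S\ref{sec:sym} and \S\ref{sec:defo}. The appendix contains what
we need about $\GT_p$.

\section{Notations and conventions}
We use the language of $\infty$-categories as in \cite{HA}. Limits, tensor
products and fixed points are derived, and $\Map$ denotes a mapping space.
``Commutative'' means $E_\infty$. We use cohomological degrees, also for spectra,
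so $H^n=\pi_{-n}$. We write $\Alg_2(\Cscr)$ for the $E_2$-algebras in $\Cscr$,
and $\Alg_2(k)$ if $\Cscr$ is the derived category of $k$. Profinite groups act
as abstract groups.

Throughout $1/2\in k$, and $X$ is as in Theorem \ref{thm:A}. For a smooth
$k$-algebra $A$ we put $T_A=\Der_k(A)$.

\section{Reminder on $E_2$-algebras}\label{sec:rem}
\subsection{Real structures}\label{sec:real}
The group $C_2$ acts on the operad $E_2$ through the reflection
$r(x,y)=(x,-y)$, and hence it acts on $\Alg_2(\Cscr)$ for every symmetric
monoidal $\Cscr$. If we view an $E_2$-algebra as an associative algebra in
associative algebras \cite[Thm 5.1.2.2]{HA} then $r$ replaces one of the two
multiplications by its opposite. A \emph{real} $E_2$-algebra is a homotopy fixed
point. If $E,E'$ are real then $C_2$ acts on $\Map(E,E')$, and the space of real
maps is $\Map(E,E')^{hC_2}$.

The underlying object of a real algebra carries an involution $\iota$. The
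reflection acts on $H_1(E_2(2))$ by $-1$. So for $E\in\Alg_2(k)$ we have on
cohomology
\begin{equation}\label{eq:iota}
\iota(ab)=\iota(a)\iota(b),\qquad \iota\{a,b\}=-\{\iota a,\iota b\}.
\end{equation}
A commutative algebra with an action of $C_2$ is real. If no action is mentioned
we take the trivial one.

Assume that $\Cscr$ has a t-structure compatible with the tensor product. The
$E_n$-algebras, $n\ge2$, which lie in the heart form an ordinary category, namely
that of the commutative algebras in the heart. A real structure on such an
algebra is simply an involution. Besides the usual t-structure we will use the
t-structures of \emph{slope} $s=1,2$ on graded spectra. Their hearts consist of
the objects whose part of weight $j$ is concentrated in degree $sj$.

\subsection{Modules}\label{sec:mod}
Let $A$ be a commutative $k$-algebra and let $\Nscr_A$ be the category of
operadic $E_2$-modules over $A$. We use the following facts.
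\begin{enumerate}
\item[(M1)] $\Nscr_A$ is a stable, presentably $E_2$-monoidal category with unit
$A$, and $\Alg_2(\Nscr_A)$ is the category of $E_2$-algebras over $k$ equipped
with a map from $A$ \cite[\S3.4.1, \S3.4.4, \S5.1.1]{HA}.
\item[(M2)] $\Nscr_A$ is the category of modules over the enveloping algebra
$U(A)$, which is the Hochschild chain algebra $A\otimes S^1$ \cite{Fr}. The class
$da\in H^{-1}U(A)$ is obtained by moving $a$ around the circle. So it acts on the
cohomology of an algebra under $A$ by $\pm\{a,-\}$.
\item[(M3)] $Z=\RHom_{\Nscr_A}(A,A)$ is an $E_3$-ring. The functor
$\Phi=\RHom_{\Nscr_A}(A,-)$ has an $E_2$-monoidal left adjoint
$F:\Mod_Z\to\Nscr_A$. The counit $F\Phi N\to N$ is an equivalence if $N$ is in the
thick subcategory generated by $A$.
\end{enumerate}
For (M3) one applies \cite[Prop.\ 7.1.2.6]{HA} to the Ind-completion of that
thick subcategory.

These constructions are natural for automorphisms of the operad $E_2$. Since $A$
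is real it follows that $\Nscr_A$ is a real $E_2$-monoidal category, that $Z$ is
a real $E_2$-algebra in associative rings, and that (M1) and (M3) are
$C_2$-equivariant.

\subsection{Indecomposables}\label{sec:ind}
Let $\Cscr$ be stable and presentably symmetric monoidal. Let $Q$ be the left
adjoint to the functor which sends $N\in\Cscr$ to the augmented $E_2$-algebra
$\one\oplus N$ with trivial multiplication. Let $\Bb^2$ be the twice iterated bar
construction. On augmented commutative algebras it is the double suspension
$\Sigma^2$, where $\Sigma\Lambda=\one\otimes_\Lambda\one$.

There is a natural map
\begin{equation}\label{eq:bar}
\Bb^2\Lambda\to\Bb^2(\one\oplus Q\Lambda)=\Sigma^2(\one\oplus Q\Lambda)
\to\one\oplus Q\Lambda[2],
\end{equation}
in which the last arrow is adjoint to $\one\oplus N\cong\Omega^2(\one\oplus N[2])$.
This map is an equivalence \cite{BM,Fr}. Indeed both sides commute with sifted
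colimits, and for the free algebra on $N$ both sides are $\one\oplus N[2]$.

\subsection{Filtrations}\label{sec:fil}
A filtered spectrum is a functor $(\ZZ,\le)\to\mathrm{Sp}$. We call the index the
weight and we write $(n)$ for the shift of weights by $n$. For a spectrum $M$ put
$W_jM=\tau^{\le2j}M$.

The filtered spectra whose part of weight $j$ lives in degrees $\le2j$ are closed
under colimits and tensor products. On this subcategory the colimit is a symmetric
monoidal functor, and $W$ is its fully faithful right adjoint. This adjunction
passes to modules and algebras. Hence for an $E_3$-ring $Z$ the functor
\begin{equation}\label{eq:W}
W:\Alg_2(\Mod_Z)\to\Alg_2(\Mod_{WZ})
\end{equation}
is fully faithful.

The unit filtered spectrum is equal to the sphere $\SSp$ in all weights $\ge0$.
Let $R_n$ be the commutative algebra obtained from it by replacing the terms of
weight $\ge n$ by zero. Then $R_1$-modules are graded spectra and
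$-\otimes R_1=\gr$. If $M$ vanishes in negative weights then
$M=\lim_n M\otimes R_n$. For $n\ge1$ there is a pullback square of commutative
algebras
\begin{equation}\label{eq:square}
\begin{CD}
R_{n+1}@>>>R_1\\
@VVV @VVV\\
R_n@>>>R_1\oplus R_1(n)[1].
\end{CD}
\end{equation}
To obtain it one forms $R_n\otimes_{R_{n+1}}R_1$ and discards the weights $>n$.
The result lives in weights $0$ and $n$, so it is a trivial square zero extension
of $R_1$. The two vertical maps have the same fiber $R_1(n)$.

\section{Algebras of Schouten type}\label{sec:sch}
\subsection{Basic definitions}\label{sec:def}
\begin{definitions}
Let $A$ be a smooth $k$-algebra. An algebra of \emph{Schouten type} over $A$ is
an object $E\in\Alg_2(k)$, together with a $k$-algebra isomorphism $H^0E\cong A$,
such that
\begin{enumerate}
\item $H^jE=0$ for $j<0$;
\item the map $H^1E\to T_A:\xi\mapsto\{\xi,-\}$ is bijective;
\item the product $\wedge^j_AH^1E\to H^jE$ is bijective for all $j\geq0$.
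\end{enumerate}
A real structure on $E$ is required to induce the identity on $A$.
\end{definitions}
The map $A=\tau^{\le0}E\to E$ makes $E$ into an algebra in $\Nscr_A$, which is
real if $E$ is real. In that case $\iota=-1$ on $H^1E$, by \eqref{eq:iota} and
(2).

We let $\Sscr(X)$ be the space of sheaves $\Escr$ of $E_2$-algebras on $X$,
equipped with an isomorphism $H^0\Escr\cong\Oscr_X$, such that $\Escr(U)$ is of
Schouten type over $\Oscr_X(U)$ for every affine open $U$. Theorem \ref{thm:A}
says that $\Sscr(X)^{hC_2}$ is contractible.

\subsection{The Hochschild complex}\label{sec:hoch}
We define $\Hscr_X$ as the center \cite[\S5.3.1]{HA} of the associative algebra
$\Oscr_X$ in sheaves of complexes of $k$-modules. See \cite{Fa} for the comparison
with poly-differential operators in characteristic zero. The underlying complex
of $\Hscr_X$ is the sheaf of derived bimodule endomorphisms of $\Oscr_X$. On
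stalks, $\Oscr_X\otimes_k\Oscr_X\to\Delta^{-1}\Oscr_{X\times X}$ is a
localization. So this complex may also be computed on $X\times X$. Thus for $U$
affine $\Hscr_X(U)$ is the Hochschild complex of $\Oscr_X(U)$, and
$R\Gamma(X,\Hscr_X)$ is the Hochschild complex of the derived category of $X$
(compare \cite{LVdB}).

By the Hochschild--Kostant--Rosenberg theorem for smooth algebras $\Hscr_X$ is of
Schouten type. Passing to the opposite algebra is a symmetric monoidal involution
on associative algebras, and $\Oscr_X$ is a fixed point. Since the center is
defined by a universal property, it is a fixed point as well. Hence
$\Hscr_X\in\Sscr(X)^{hC_2}$.

\subsection{The Koszul dual}
Fix a smooth $k$-algebra $A$, an \'etale map $A\to A'$, and real algebras $E,E'$
of Schouten type over $A,A'$. We view both as real algebras in $\Nscr_A$ and we
use the notations of (M3).

\begin{lemmas}\label{lem:kos}
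\begin{enumerate}
\item $\Phi E'$ is concentrated in degree zero, where it is equal to $A'$.
Likewise $\Phi E=A$.
\item $H^\cdot Z=\Sym_AT_A$ with $T_A$ in degree two, and $\iota$ acts on
$H^{2j}Z$ by $(-1)^j$.
\item There is a $C_2$-equivariant equivalence
\[
\Map_{\Alg_2(\Nscr_A)}(E,E')\cong\Map_{\Alg_2(\Mod_Z)}(\Phi E,\Phi E').
\]
\end{enumerate}
\end{lemmas}
\begin{proof}
The cohomology of $U(A)$ is the exterior algebra $\Omega=\wedge_A\Omega^1_{A/k}$,
with generators in degree $-1$. For $N\in\Nscr_A$ we have the usual spectral
sequence
\[
\Ext_\Omega(A,H^\cdot N)\Rightarrow H^\cdot\Phi N.
\]
By (M2) $\Omega$ acts on $H^\cdot E'=A'\otimes_A\wedge_AT_A$ by contraction, up to
signs. Hence $H^\cdot E'$ is the coinduced module $\Hom_A(\Omega,A')$. So for
$N=E'$ the left hand side reduces to $\Hom_A(A,A')$. This proves (1).

For $N=A$ the left hand side is the Koszul dual algebra $\Sym_AT_A$, with
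$\Sym^j_AT_A$ in total degree $2j$. So the spectral sequence degenerates. As it is
multiplicative, we get the first part of (2). Now apply $\Phi$ to
$A\to E\to\tau^{\ge1}E$. By (1) the connecting map
\[
H^1E=H^1\Phi(\tau^{\ge1}E)\to H^2Z
\]
is an isomorphism, and it commutes with $\iota$. Thus $\iota=-1$ on $H^2Z$. Since
$\iota$ is an $A$-algebra automorphism of $H^\cdot Z$ this proves (2).

The algebra $U(A)$ lives in degrees $\le0$ and $H^0U(A)=A$. So the $U(A)$-module
$E$ is a finite extension of shifts of the $A$-modules $\wedge^jT_A$. These are
finitely generated and projective. Hence $F\Phi E\cong E$ by (M3), and (3) follows
by adjunction.
\end{proof}

\section{Rigidity in the affine case}\label{sec:aff}
\subsection{A tower of obstructions}
We keep the notations of the previous section. The following result is the heart
of the paper.

\begin{theorems}\label{thm:aff}
The space of real maps $E\to E'$ inducing the given map $A\to A'$ is contractible.
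\end{theorems}
\begin{proof}
We have $\Map_{\Alg_2(k)}(A,E')=\Hom_{k\text{-alg}}(A,A')$. So by (M1) the space in
question is $M^{hC_2}$ with $M=\Map_{\Alg_2(\Nscr_A)}(E,E')$.

\begin{step}
We write $M$ as the limit of a tower. Put $B=W\Phi E$, $B'=W\Phi E'$ and
\begin{align*}
M_n&=\Map_{\Alg_2(\Mod_{WZ})}(B,B'\otimes R_n),\\
D_n&=\Map_{\Alg_2(\Mod_{WZ})}\bigl(B,B'\otimes(R_1\oplus R_1(n)[1])\bigr).
\end{align*}
By Lemma \ref{lem:kos}(1), $B'$ is equal to $A'$ in weights $\ge0$ and to zero in
negative weights. Using Lemma \ref{lem:kos}(3), \eqref{eq:W} and
\eqref{eq:square} we find
\begin{equation}\label{eq:tower}
M=\lim_nM_n,\qquad M_{n+1}=M_n\times_{D_n}M_1.
\end{equation}
These identifications are $C_2$-equivariant, since $W$ is lax symmetric monoidal
and \eqref{eq:square} is a diagram of commutative algebras.
\end{step}

\begin{step}
We show that $M_1$ is contractible. Put $P=\gr WZ$. By Lemma \ref{lem:kos} the part
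of weight $j$ of $P$ is $\Sym^j_AT_A[-2j]$, whereas $\gr B=A$ and $\gr B'=A'$ sit in
weight zero. All three lie in the heart of the t-structure of slope two. Therefore
$P$ is commutative, and $\gr B$, $\gr B'$ are the commutative $P$-algebras given by
$P\to A\to A'$. Moreover the real structures are those coming from the involution
$\epsilon=(-1)^j$ of $P$ and from the identity on $A$ and $A'$.

By adjunction $M_1=\Map_{\Alg_2(\Mod_P)}(A,A')$. As we are in the heart, this is the
set of $P$-algebra homomorphisms $A\to A'$. It has one element.
\end{step}

\begin{step}
We describe $D_n$. From now on we work in graded $A$-modules. There $P$ is an
augmented commutative algebra. Put
\[
\Lambda=A\otimes_PA=\Sigma P.
\]
This is an augmented commutative algebra with the involution $\Sigma\epsilon$, and
hence it is a real augmented $E_2$-algebra. Put $N=A'(n)[1]$, with trivial
$C_2$-action. Base change along $P\to A$ yields
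\[
D_n=\Map_{\Alg_2(\Mod_P)}(A,A'\oplus N)=\Map_{\Alg_2(\Mod_A)}(\Lambda,A'\oplus N).
\]
The space of maps $\Lambda\to A'$ is $M_1$, which is contractible, and we have
$A\oplus N=A\times_{A'}(A'\oplus N)$. So $D_n$ is the space of augmented maps
$\Lambda\to A\oplus N$. That is, $C_2$-equivariantly,
\begin{equation}\label{eq:D}
D_n=\Omega^\infty\RHom_A(Q\Lambda,N),
\end{equation}
where on the right we take maps preserving the weight.
\end{step}

\begin{step}
By Lemma \ref{lem:sign} below the generator of $C_2$ acts by $-1$ on the cohomology
of $\RHom_A(Q\Lambda,N)$. Since $2$ is invertible in $A$, the homotopy fixed points
of this complex vanish. Hence $D_n^{hC_2}$ is contractible. Fixed points commute
with limits. So by \eqref{eq:tower} and Step 2 all $M_n^{hC_2}$ are contractible,
and so is $M^{hC_2}$.\qedhere
\end{step}
\end{proof}

\subsection{The sign}
It remains to justify the sign which was used in the last step.

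\begin{lemmas}\label{lem:sign}
The involution $\kappa$ of $Q\Lambda$ induced by the real structure of $\Lambda$ is
homotopic to $-1$.
\end{lemmas}
\begin{proof}
The bar constructions of an algebra and of its opposite are identified by
exchanging the two outer factors. So if $L$ is a real augmented $E_2$-algebra then
$\Bb^2L$ has an involution $\theta_L$, natural in $L$. Assume that $L$ is
commutative and that its real structure comes from an involution $e$. Then
\begin{equation}\label{eq:theta}
\theta_L=\phi\circ\Sigma^2e,
\end{equation}
where $\phi$ reverses one of the two suspension coordinates.

We first show that $\theta_\Lambda$ is homotopic to the identity. Let $\tau$ be the
automorphism of $\Lambda=\Sigma P$ which reverses the suspension coordinate, i.e.\
which exchanges the two factors of $A\otimes_PA$. The Koszul resolution shows that
$H^\cdot\Lambda$ is the exterior algebra on $T_A=\Tor_1^P(A,A)$, which is placed in
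weight one and degree one. Thus $\Lambda$ is in the heart of the t-structure of
slope one, and its automorphisms are determined by their effect on $T_A$. Both
$\tau$ and $\Sigma\epsilon$ act on $T_A$ by $-1$. Hence $\Sigma\epsilon\simeq\tau$
as maps of augmented commutative algebras.

Now $\Bb^2\Lambda=\Sigma^3P$ is the tensor product of $P$ with the pointed space
$S^3$, formed in augmented commutative algebras. By \eqref{eq:theta} the map
$\theta_\Lambda\simeq\phi\circ\Sigma^2\tau$ is induced by the self-map of $S^3$ which
reverses two coordinates. This self-map has degree one. So
$\theta_\Lambda\simeq1$.

The unit $\Lambda\to A\oplus Q\Lambda$ is a real map, if the commutative algebra on
the right is given the involution $\kappa$. The last arrow in \eqref{eq:bar} turns
$\phi$ into $-1$ on $Q\Lambda[2]$. Applying \eqref{eq:theta} to
$L=A\oplus Q\Lambda$, we see that the equivalence \eqref{eq:bar} turns
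$\theta_\Lambda$ into $-\kappa$ on $Q\Lambda[2]$. Therefore $-\kappa\simeq1$.
\end{proof}

\section{Global rigidity}\label{sec:glob}
\subsection{The global case}
\begin{proof}[Proof of Theorem \ref{thm:A}]
By \S\ref{sec:hoch} the space $\Sscr(X)^{hC_2}$ is not empty. Let $\Escr,\Escr'$ be
two of its points. The affine opens form a basis of $X$ which is closed under
intersections. So maps of sheaves may be computed on this basis. Hence the space of
real maps $\Escr\to\Escr'$ which are the identity on $\Oscr_X$ is a limit, indexed
by the inclusions $V\subset U$ of affine opens, of the spaces of real maps
$\Escr(U)\to\Escr'(V)$ inducing the restriction $\Oscr_X(U)\to\Oscr_X(V)$. By Theorem
\ref{thm:aff} each term is contractible, and hence so is the limit.

Any such map preserves the bracket, so it induces the identity of $\Tscr_X$ on
$H^1$. It also preserves the product. Therefore it is an equivalence.
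\end{proof}

\subsection{Characteristic zero}\label{sec:zero}
Assume $\QQ\subset k$. A rational Drinfeld associator defines a map from the operad
of parenthesized braids to the operad of chord diagrams. By \cite{Ta2} (see
\cite{Fre} for the unital version) this identifies $C_\ast(E_2,\QQ)$ with the
Gerstenhaber operad. Take the associator to be even, which is possible by
\cite{Dr,BN}. Then the mirror image of braids corresponds to changing the sign of
all chords. So the identification is $C_2$-equivariant, where $C_2$ acts on the
Gerstenhaber operad by changing the sign of the bracket.

The Schouten algebra $\wedge^\cdot\Tscr_X$, with zero differential and with the
involution $(-1)^j$, now defines a point of $\Sscr(X)^{hC_2}$. Theorem \ref{thm:A}
gives an equivalence of sheaves of $E_2$-algebras
\[
\wedge^\cdot\Tscr_X\cong\Hscr_X
\]
which depends on the associator and on nothing else. This is the global formality
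theorem.

\section{The Grothendieck--Teichm\"uller symmetry}\label{sec:sym}
In this section $p$ is odd and $k$ is a $\ZZ_p$-algebra. The action of $\GT_p$ on the
operad $C_\ast(E_2,\ZZ_p)$ (Appendix \ref{app}) gives an action on the category
$\Alg_2(k)$. It fixes underlying complexes and it fixes commutative algebras.

\subsection{The main result}
\begin{proof}[Proof of Theorem \ref{thm:B}]
On cohomology an element of $\GT_p$ leaves the product unchanged and multiplies the
bracket by a unit. So it preserves algebras of Schouten type, and $\GT_p$ acts on
$\Sscr(X)$. Complex conjugation generates a central subgroup $C_2\subset G$, which
acts as in \S\ref{sec:real}. By Theorem \ref{thm:A}
\[
\Sscr(X)^{hG}=\bigl(\Sscr(X)^{hC_2}\bigr)^{h(G/C_2)}
\]
is contractible. Thus the real structure of $\Hscr_X$ extends uniquely to the
structure of a homotopy fixed point for $G$.

In particular $G$ acts on the underlying complex, by operators $\psi_\sigma$, and the
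structure maps of the $E_2$-algebra are equivariant. On cohomology this gives
\begin{equation}\label{eq:psi}
\psi_\sigma(ab)=\psi_\sigma(a)\psi_\sigma(b),\qquad
\psi_\sigma\{a,b\}=\chi(\sigma)\{\psi_\sigma a,\psi_\sigma b\}.
\end{equation}
Since $\psi_\sigma$ is the identity on $\Oscr_X$, the second formula shows that it is
$\chi(\sigma)^{-1}$ on $\Tscr_X$. The first one then gives its effect on
$\wedge^j\Tscr_X$.
\end{proof}

Fix a subgroup $\mu\subset G$ which is mapped isomorphically by $\chi$ to the group of
$(p-1)$-th roots of unity (Lemma \ref{lem:G}).

\begin{corollarys}\label{cor:grading}
There is a decomposition
\[
\HH^\cdot(X)=\bigoplus_{w\in\ZZ/(p-1)}\HH^\cdot(X)_w
\]
for which the cup product has degree $0$ and the Gerstenhaber bracket has degree $-1$.
The summand $\HH^\cdot(X)_w$ is the abutment of a spectral sequence with terms
$H^i(X,\wedge^j\Tscr_X)$, $j\equiv w\bmod p-1$.
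\end{corollarys}
\begin{proof}
The order of $\mu$ is invertible in $\ZZ_p$ and its characters are the powers of
$\chi$. Let $\HH^\cdot(X)_w$ be the summand on which $\mu$ acts by $\chi^{-w}$. Now use
\eqref{eq:psi} and the equivariance of the local-to-global spectral sequence.
\end{proof}

\subsection{Affine space}
\begin{propositions}
If $X$ is an affine space then $\Hscr_X(X)$ is a homotopy fixed point for the whole
group $\GT_p$.
\end{propositions}
\begin{proof}
Let $A=k[x_1,\ldots,x_d]$ with $\deg x_i=1$, and carry out \S\ref{sec:sch} and
\S\ref{sec:aff} with this additional grading and without real structures. We have
$P=A\otimes_kP_0$, where $P_0$ is the symmetric algebra on the $\partial/\partial x_i$.
Hence $Q\Lambda=A\otimes_kQ(\Sigma P_0)$, and the part of weight $n$ of $Q(\Sigma P_0)$
has degree $-n$ for the new grading. As $A$ has nothing in negative degrees,
\eqref{eq:D} shows that $D_n$ itself is contractible. Thus the space of graded algebras
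of Schouten type over $A$ is contractible. It contains the Hochschild complex and it is
acted upon by $\GT_p$.
\end{proof}
So for affine space the action constructed in the next section extends to $\GT_p$, and
we may restrict it along $\operatorname{Gal}(\overline\QQ/\QQ)\to\GT_p$.

\section{Noncommutative deformations}\label{sec:defo}
In this section $k$ is a field of odd characteristic $p$ and $H=R\Gamma(X,\Hscr_X)$.

\subsection{The action}
Let $\Def_X$ be the formal moduli problem associated to the deformations of the derived
category of $X$ as a $k$-linear category. We consider it on commutative Artinian (DG-)algebras
$R$ with residue field $k$. By \cite[\S5.3]{DAGX}
\begin{equation}\label{eq:def}
\Def_X(R)=\Map_{\Alg_2(k)}(R^!,H).
\end{equation}
Here $R^!$ is the $E_2$-Koszul dual of $R$. It is characterized by
\begin{equation}\label{eq:dual}
\Map_{\Alg_2(k)}(L,R^!)=\Map_{\Alg_2(k)_{R/}}(R\otimes L,k).
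\end{equation}
Forgetting from algebras to modules gives a map $R^!\to\RHom_{U(R)}(R,k)$, which is an
equivalence \cite[\S5.3.1]{HA}. If $R=k\oplus k[m]$ then $R^!$ is free on one generator
of degree $m+2$ \cite[\S4.5]{DAGX}. Evaluation on this generator identifies
$\pi_0\Def_X(R)$ with $\HH^{m+2}(X)$. For $m=0,1$ we obtain the tangent space and the
obstruction space.

\begin{proof}[Proof of Theorem \ref{thm:C}]
The action of $G$ on $\Alg_2(k)$ is by restriction along automorphisms of the operad. So
it commutes with tensoring by a commutative algebra $R$. By \eqref{eq:dual} $R^!$ is then
a homotopy fixed point, functorially in $R$. By Theorem \ref{thm:B} so is $H$. Hence $G$
acts on the functor \eqref{eq:def}.

Let $R=k\oplus k[m]$, with generator $\varepsilon$, and let $I$ be the fiber of
$U(R)\to R$. Then $I$ lives in degrees $\le-m-1$, and $H^{-m-1}I$ is generated by
$d\varepsilon$. Therefore
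\[
H^{m+2}R^!=H^{m+1}\RHom_{U(R)}(I,k)
\]
is the line dual to $d\varepsilon$. Since $d\varepsilon$ is the operator
$\pm\{\varepsilon,-\}$, it is multiplied by $\chi(\sigma)$ under $\sigma\in G$. So the
generator $u$ of $R^!$ is multiplied by $\chi(\sigma)^{-1}$. For $f:R^!\to H$ we find
\[
(\sigma f)(u)=\psi_\sigma f(\sigma^{-1}u)=\chi(\sigma)\psi_\sigma f(u).\qedhere
\]
\end{proof}

\subsection{Two consequences}
\begin{corollarys}
Assume that $X$ is proper. Then the hull of $\pi_0\Def_X$ has a presentation
$k[[t_1,\ldots,t_a]]/(f_1,\ldots,f_b)$ which is homogeneous for a $\ZZ/(p-1)$-grading.
For every $w$ there are $\dim\HH^2(X)_w$ variables and at most $\dim\HH^3(X)_w$ equations
of degree $w-1$.
\end{corollarys}
\begin{proof}
Let $R$ be the hull. By its uniqueness every $\sigma\in\mu$ lifts to an automorphism of
$R$. The pairs consisting of an element of $\mu$ and a lift form an extension of $\mu$ by
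a closed group of automorphisms of $R$ which are tangent to the identity. The latter group
has a complete filtration whose quotients are $\FF_p$-vector spaces. As $|\mu|$ is prime to
$p$ the extension splits. So $\mu$ acts on $R$, compatibly with the versal deformation.

Choose an equivariant minimal presentation $R=S/J$, with $(S,\mathfrak m)$ the power series
ring on $\HH^2(X)^\ast$. The obstruction to lifting the versal deformation to
$S/\mathfrak mJ$ gives the usual injection $(J/\mathfrak mJ)^\ast\to\HH^3(X)$. It is
equivariant by naturality. Finally, by Theorem \ref{thm:C}, $\mu$ acts on the dual of
$\HH^i(X)_w$, $i=2,3$, by $\chi^{w-1}$.
\end{proof}

Let $\mu$ act on $k[\hbar]$ by $\sigma\hbar=\chi(\sigma)\hbar$. By an \emph{equivariant
quantization modulo $\hbar^n$} we mean a point of $\Def_X(k[\hbar]/\hbar^n)^{h\mu}$, for the
diagonal action. For $n=2$ these are classified by $\HH^2(X)_2$. If $X$ is affine this is
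the space of all bivector fields.

\begin{corollarys}
Let $n\ge2$. Assume that $H^{3-j}(X,\wedge^j\Tscr_X)=0$ for those $0\le j\le3$ which satisfy
$j\equiv n+1\bmod p-1$. Then every equivariant quantization modulo $\hbar^n$ extends to one
modulo $\hbar^{n+1}$. In particular, for any $X$ there is no obstruction unless
$n\equiv-1,0,1,2$, and for $X$ affine there is none unless $n\equiv2\bmod p-1$.
\end{corollarys}
\begin{proof}
There is an equivariant pullback presentation
\[
k[\hbar]/\hbar^{n+1}=k[\hbar]/\hbar^n\times_{k\oplus k\hbar^n[1]}k.
\]
Both $\Def_X$ and the homotopy fixed points preserve it. Since $|\mu|$ is invertible in $k$,
the obstruction lies in
\[
\pi_0\bigl(\Def_X(k\oplus k\hbar^n[1])^{h\mu}\bigr)=(\HH^3(X)\otimes k\hbar^n)^\mu
=\HH^3(X)_{n+1}.
\]
This group vanishes by Corollary \ref{cor:grading}.
\end{proof}

\appendix
\section{Reminder on the pro-$p$ Grothendieck--Teichm\"uller group}\label{app}
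We follow \cite{Dr,Fre,BH}. The operad $E_2$ is equivalent to the nerve of the operad in
groupoids of parenthesized braids. Its objects are represented by configurations on the
horizontal axis, and the reflection $r$ sends a braid to its mirror image.

The group $\GT_p$ consists of the automorphisms of the pro-$p$ completion of this operad
which fix the objects. Its action on the completed pure braid group on two strands is a
character $\chi:\GT_p\to\ZZ_p^\times$. This character is surjective, since it extends the
cyclotomic character of $\operatorname{Gal}(\overline\QQ/\QQ)$. The mirror image is an element
$c$ of order two, the image of complex conjugation.

The pure braid groups have the same mod $p$ cohomology as their pro-$p$ completions. Hence the
continuous $\ZZ_p$-chains of the completed operad are a model for $C_\ast(E_2,\ZZ_p)$. In this
way $\GT_p$ acts on $C_\ast(E_2,\ZZ_p)$. The action is trivial on $H_0$, it is given by $\chi$
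on $H_1(E_2(2))$, and $c$ acts as the reflection.

\begin{lemma}\label{lem:G}
Let $p$ be odd and let $G$ be the centralizer of $c$. Then $\chi(G)=\ZZ_p^\times$, and $G$
contains a subgroup $\mu$ which $\chi$ maps isomorphically to the $(p-1)$-th roots of unity.
\end{lemma}
\begin{proof}
The kernel of $\chi$ acts faithfully on the free pro-$p$ group of rank two, and trivially on
its abelianization. So it is a pro-$p$ group, and hence so is the kernel $K$ of
$\GT_p\to\FF_p^\times$. By the Schur--Zassenhaus theorem $K$ has a complement $\mu$ containing
$c$. As $\mu$ is abelian we have $\mu\subset G$. Finally $\chi:K\to1+p\ZZ_p$ is a surjection of
pro-$p$ groups. It stays surjective on the fixed points of $c$, because $c$ has order prime
to $p$.
\end{proof}

\end{document}
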